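\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\g}{\mathfrak g}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
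\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}

\begin{document}
\title[The Kuga--Satake correspondence in Picard rank fifteen]
{Algebraicity of the Kuga--Satake correspondence for $K3$ surfaces of Picard rank fifteen}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a complex projective $K3$ surface. We prove that the Kuga--Satake correspondence of $X$ is algebraic, and that the Hodge conjecture holds for all powers of $X$, if $X$ has Picard rank $15$ and the discriminant group of its Picard lattice is cyclic at the primes $p\geq 5$. The same holds for every $X$ of larger Picard rank, and every $K3$ surface of Picard rank $15$ is Hodge similar to one for which it holds. The cycles come from the relative extension complex over a product of two moduli spaces of stable objects on an abelian surface. Its degeneracy locus yields a Lagrangian correspondence. We quantize this correspondence, compose it with its adjoint, and use Fourier--Mukai transforms to turn the resulting non-commutative deformation into a commutative one.
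\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The Kuga--Satake correspondence}
Let $X$ be a complex projective $K3$ surface of Picard rank $\rho$. Its \emph{transcendental space} $T(X)$ is the orthogonal complement of $\Pic(X)$ in $H^2(X,\Q)$. The intersection form on $T(X)$ has signature $(2,20-\rho)$. The Clifford algebra $C(T(X))$ carries a Hodge structure of weight one, and is the first cohomology of an abelian variety $KS(X)$, defined up to isogeny. Left multiplication and a polarization give an embedding of Hodge structures
\begin{equation}\label{eq-KS}
T(X)\longrightarrow H^1(KS(X),\Q)^{\otimes 2}\subset H^2(KS(X)^2,\Q).
\end{equation}

\begin{defi}
The \emph{Kuga--Satake correspondence of $X$ is algebraic}, if (\ref{eq-KS}) is induced by an algebraic cycle on $X\times KS(X)^2$ with rational coefficients.
\end{defi}

The even Clifford algebra leads to an equivalent condition. The Hodge conjecture predicts that the condition always holds. Let $U$ be the hyperbolic plane over $\Q$, and let $\langle a_1,\dots,a_k\rangle$ be the diagonal quadratic space with entries $a_i$.

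\begin{thm}\label{main-thm}
Assume that $T(X)$ embeds isometrically in $U^{2}\oplus\langle -m,-a,-c\rangle$, where $m\in\{1,2,3,6\}$ and $a$, $c$ are arbitrary positive rational numbers. Then the Kuga--Satake correspondence of $X$ is algebraic.
\end{thm}

We deduce this from Theorem \ref{thm-family} below. Every rational quadratic space of signature $(2,5)$ has the shape $U^2\oplus\langle -m,-a,-c\rangle$ for some $m>0$. So Theorem \ref{main-thm} covers a five-dimensional family in each similarity class of such spaces.

Algebraicity is classical for Kummer surfaces \cite{Mo}. Paranjape proved it for double planes branched along six lines \cite{Pa}. Floccari proved it whenever $T(X)$ embeds in $U^3\oplus\langle-m\rangle$ for some $m>0$, which gives infinitely many four-dimensional families of Picard rank $16$ \cite{Fl}; see also \cite{FF}. The preprint \cite{O1} treats the subspaces of $U^2\oplus\langle-1\rangle^4$. These form one family of Picard rank $14$, whose members of Picard rank $15$ lie in a single similarity class. A proof for all $K3$ surfaces was announced in \cite{O2} and then withdrawn; see \cite{LS}. We make no use of it.

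\subsection{Deforming a relative extension complex}
Markman's hyperholomorphic sheaf is the relative extension sheaf of two copies of a universal sheaf. It deforms canonically over the square of every manifold of $K3^{[n]}$-type \cite{M1}. Its analogue for abelian surfaces deforms with manifolds of generalized Kummer type \cite{M2}. These have $b_2=7$, so their projective deformations reach transcendental spaces of dimension at most $6$. To reach dimension $7$ we take the relative extension complex of two \emph{different} moduli spaces, and deform it in a non-commutative direction.

\begin{thm}\label{thm-family}
Set $T':=U^2\oplus\langle-2,-a,-c\rangle$, with $a,c>0$. Over a non-empty Zariski open subset $\cB$ of an arithmetic quotient of the period domain of $T'$ there exist a smooth projective family of $K3$ surfaces $X_t$ and a family of abelian varieties $Y_t$, with the following properties.
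\begin{enumerate}
\item $H^2(X_t,\Q)$ contains $T'$, with the period $t$.
\item $H^1(Y_t,\Q)$ is associated to a representation of $\Spin(T')$, whose complexification is a multiple of the spin representation.
\item For very general $t$, an algebraic cycle induces a non-zero homomorphism $T(X_t)\to H^*(Y_t,\Q)$.
\end{enumerate}
\end{thm}

Both theorems are proven in Section \ref{sec-proof}. In Section \ref{sec-locus} we construct a Lagrangian subvariety of $S\times B\times N$. Here $S$ is a $K3$ surface, $B$ is an abelian variety, and $N$ is a product of two manifolds of generalized Kummer type. Composing it with its transpose eliminates $N$. In Section \ref{sec-convolution} we show that the composition mixes the cohomologies of $S$ and $B$. This comes down to the positivity of a coefficient of a theta series. In Section \ref{sec-quantization} we quantize, and we find commutative Fourier--Mukai partners for the quantizations of $S$ and of $B\times B^{op}$.

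\begin{rem}
Voisin showed that a smooth Lagrangian deforms along its Hodge locus \cite{Vo}. Markman and Beckmann studied the same phenomenon in non-commutative directions \cite{M4,Be}. The passage from non-commutative deformations of $B$ to commutative deformations of $B\times\hat B$ is taken from Markman's work on Weil classes \cite{M3}. There the deformation is provided by semiregularity, and in \cite{M1,M2} by slope-stability. Here it is provided by the quantization theorem of \cite{DS}.
\end{rem}

\subsection{The Hodge conjecture for powers}

\begin{cor}\label{cor-rank}
The Kuga--Satake correspondence of $X$ is algebraic in each of the following cases.
\begin{enumerate}
\item $\rho=15$, and the $p$-part of the discriminant group of $\Pic(X)$ is cyclic for every prime $p\geq5$.
\item $\rho\geq 16$.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor-hodge}
Let $X$ be as in Theorem \ref{main-thm} or Corollary \ref{cor-rank}. Then the Hodge conjecture holds for $X^k$, for every $k$.
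\end{cor}

The corollaries are proven at the end of Section \ref{sec-proof}. The step from the Kuga--Satake correspondence to powers is due to \cite{O1}, and we include a short argument for it. Our method does not reach Picard rank $14$ or less, nor those surfaces of Picard rank $15$ which fail the hypothesis of Theorem \ref{main-thm}.

\section{The degeneracy locus of the relative extension complex}\label{sec-locus}

The Mukai pairing on the even cohomology of a surface is
\[
((r,\ell,s),(r',\ell',s'))=\ell\ell'-rs'-r's.
\]
After multiplying $a$ by a square, we may assume that $a$ is an integer and $a\geq3$. Choose a positive multiple $r$ of $2a$, such that $d:=2+r^2a$ satisfies $d>1024a^3$. Let $A$ be an abelian surface, whose N\'eron--Severi group is generated by a class $H$ with $H^2=2d$. Set $\Lambda:=H^{ev}(A,\ZZ)$, let $\Lambda_{alg}$ be its algebraic part, and let $\sigma$ span $H^{2,0}(A)$. Set
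\[
v:=(r,H,ra),\qquad w:=(1,0,-a),\qquad u:=v+w,\qquad P:=\ZZ v\oplus\ZZ w.
\]
Then $v^2=4$, $w^2=2a$, and $(v,w)=0$. Let $P^\perp$ be the orthogonal complement of $P$ in $\Lambda$, and let $y_\perp$ be the projection of a class $y$ to $P^\perp_\Q$. The classes $v$, $w$, $(0,0,1)$ form a basis of $\Lambda_{alg}$, which has determinant $-2d$. Hence
\begin{equation}\label{eq-gap}
y_\perp^2\leq -d/4a,\qquad\mbox{for all } y\in\Lambda_{alg}\setminus P.
\end{equation}

There is a stability condition on $D^b(A)$, whose central charge $\zeta$ is the pairing with a class in $P_\C$ \cite{Br}. Changing the sign of $H$ reverses the orientation of $(\zeta(v),\zeta(w))$. Using the $\widetilde{GL}_2^+(\mathbb R)$-action, we may thus assume that $\zeta(v)=1$ and $\zeta(w)=i$. The Mukai vector $y$ of a stable object satisfies $y^2\geq0$. So (\ref{eq-gap}) yields the implication
\begin{equation}\label{eq-lattice}
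|\zeta(y)|\leq\sqrt2\quad\Longrightarrow\quad y\in P\ \mbox{ and }\ \zeta(y)\in\ZZ[i].
\end{equation}
In particular, semistable objects of class $v$, $u$, or $w$ are stable. Let $M(v)$, $M(u)$, $M(w)$ be their moduli spaces, the phases being $0$, $\frac14$, $\frac12$.

Given a family $\cE$ of objects and $x\in\Lambda_\C$, let $\theta_\cE(x)$ be the degree $2$ summand of $(x,\ch\cE)$, the pairing being taken along $A$. We use the following facts, for $y\in\{u,v,w\}$ \cite{Y1,MYY}.
\begin{itemize}
\item $M(y)$ is smooth and projective of dimension $y^2+2$. A quasi-universal family defines $\theta_y:y^\perp\to H^2(M(y),\ZZ)$, and $\theta_y(\sigma)$ is a symplectic form.
\item The Albanese fiber $K(y)$ is simply connected. The action of $J:=A\times\hat A$ defines a finite \'etale cover $K(y)\times J\to M(y)$.
\item $S:=K(v)$ is a $K3$ surface, and $(\theta_v(x)|_S)^2=2x^2$.
\end{itemize}
The first and last entries of $u$ are coprime, and so are those of $w$. Hence there are universal objects $\cG$ over $A\times M(u)$ and $\cE$ over $A\times M(w)$.

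The next lemma is a known lattice point argument; compare \cite{LLPZ}.

\begin{lem}\label{lem-cone}
Let $G\in M(u)$ and $E\in M(w)$, and complete a non-zero morphism $f$ to an exact triangle
$F\xrightarrow{\iota}G\xrightarrow{f}E\xrightarrow{e}F[1]$. Then $F$ belongs to $M(v)$.
\end{lem}

\begin{proof}
The stable factors of $F$ have phases in $[-\frac12,\frac14]$. Ordered by decreasing phase, their charges form a path from $0$ to $1$ inside the triangle with vertices $0$, $1+i$, $1$. The vertices of the path lie in $\ZZ[i]$, by (\ref{eq-lattice}), and the triangle contains only three such points. So either $F$ is stable, or its first Harder--Narasimhan factor $G'$ is stable of charge $1+i$. In the latter case $G'\to G$ is non-zero, since $\Hom(G',E[-1])=0$. It is then an isomorphism, which forces $f=0$.
\end{proof}

The groups $\Ext^j(G,E)$ vanish for $j\neq0,1$, by stability and Serre duality. So the relative extension complex of $\cG$ and $\cE$ over $M(u)\times M(w)$ is represented by a homomorphism $K^0\to K^1$ of vector bundles. The rank of $K^1-K^0$ is $(u,w)=2a$. Let $Z$ be the zero scheme of the induced section of $K^1(1)$ over the bundle $\PP(K^0)$ of lines. It parametrizes triples $(G,E,[f])$. We get an exact triangle
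\begin{equation}\label{eq-triangle}
\cF\to\cG\to\cE\otimes\cO_Z(1)
\end{equation}
over $A\times Z$. By Lemma \ref{lem-cone} we get morphisms
\[
\nu:Z\to M(v)\times M(u)\times M(w),\qquad \pi:Z\to M(u)\times M(w).
\]
Set $\theta:=\theta_v+\theta_w-\theta_u$. The triangle (\ref{eq-triangle}) gives
\begin{equation}\label{eq-vanishing}
\nu^*\theta(x)=0,\qquad \mbox{for all } x\in P^\perp_\C.
\end{equation}
Let $Z^\circ\subset Z$ be the open subset where $\dim\Hom(G,E)=1$.

\begin{lem}\label{lem-Z}
$Z$ is a local complete intersection of pure dimension $2a+7$, the morphism $\nu$ is finite, and $\dim(Z\setminus Z^\circ)\leq5$. Furthermore, $\nu$ embeds $Z^\circ$ as a smooth subvariety, which is Lagrangian with respect to $\theta(\sigma)$.
\end{lem}

\begin{proof}
Let $C\to\PP\Hom(G,E)$ be a morphism of degree $k>0$ from a smooth curve. The Chern character of $\cF$ over $A\times C$ is $v-kw\otimes[pt]$. If $C$ were contracted in $M(v)$, then $w$ would be proportional to $v$. So $\PP\Hom(G,E)\to M(v)$ is finite, and hence $\nu$ is finite. The image of $\PP\Hom(G,E)$ lies in an Albanese fiber, which is a $K3$ surface. Therefore $\dim\Hom(G,E)\leq2$.

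Assume that the dimension is $2$. The class $w$ is primitive in $\Lambda/\ZZ v$, so $\PP^1\to M(v)$ is birational onto its image. The image determines the family $\cF$ over $\PP^1$ up to a line bundle, and the Chern character fixes the line bundle. The family determines $E[-1]=R\Gamma(\cF(-1))$ and $G[-1]=R\Gamma(\cF(-2))$. Now $S$ is not uniruled, so the rational curves in $M(v)$ form countably many $J$-orbits. Hence $\dim(Z\setminus Z^\circ)\leq4+1$.

At a point of $Z^\circ$, the scheme $Z$ is smooth of the expected dimension $2a+7$, provided the homomorphism
\[
\Ext^1(E,G)\to\Ext^1(G,G)\oplus\Ext^1(E,E),\qquad \eta\mapsto(\eta f,f\eta)
\]
is injective. Let $\eta$ be in the kernel. Since $f\eta=0$, we have $\eta=\iota e'$ with $e'\in\Ext^1(E,F)$. Since $\iota e'f=0$, we have $e'f=ef'$ with $f'\in\Hom(G,E)=\C f$. Thus $e'f=0$, and so $e'$ is a multiple of $e$, as $F$ is simple. Hence $\eta=0$.

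Every component of $Z$ has dimension at least $2a+7$, and so meets $Z^\circ$. It follows that the section defining $Z$ is regular. The morphism $\pi$ embeds $Z^\circ$. The form $\theta(\sigma)$ vanishes on a resolution of $Z$, by (\ref{eq-vanishing}), and the target of $\nu$ has dimension $4a+14$.
\end{proof}

Set $N:=K(u)\times K(w)$ and $B:=J^3$. Compose the product of the three \'etale covers with multiplication by $2$ on $B$. We get a finite \'etale cover
\[
M:=S\times B\times N\longrightarrow M(v)\times M(u)\times M(w).
\]
Let $\tilde\nu:\tilde Z\to M$ be the pullback of $\nu$. The pullback of $\theta(x)$ to $M$ decomposes as $\theta_S(x)+\theta_B(x)+\theta_N(x)$.

By adjunction, $\omega_Z$ is the tensor product of $\cO_Z(2a)$ with the pullback of a line bundle on $M(u)\times M(w)$. The pullback of any line bundle on $B$ under multiplication by $2$ is a square. So there is a line bundle $D$ on $N$, such that $\omega_{\tilde Z}\otimes D^{-1}$ has a square root. Fix one. It defines a square root $\omega_{\tilde Z}^{1/2}$, twisted by the $\mu_2$-gerbe of square roots of $D$. Set
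\[
\cL:=\tilde\nu_*\,\omega_{\tilde Z}^{1/2}.
\]

\begin{lem}\label{lem-mukai-vector}
The sheaf $\cL$ is Cohen--Macaulay, and $\ch(\cL)\sqrt{\td M}=\tilde\nu_*[\tilde Z]$.
\end{lem}

\begin{proof}
The first statement follows from Lemma \ref{lem-Z}. Set $\cE':=\cE\otimes\cO_Z(1)$, and write $\chi$ for the class of a relative extension complex. Modulo trivial bundles, the virtual tangent bundle of $Z$ is
$T_Z=\chi(\cG,\cE')-\chi(\cG,\cG)-\chi(\cE',\cE')$.
Serre duality and (\ref{eq-triangle}) give
\[
T_Z+T_Z^\vee=-\chi(\cF,\cF)-\chi(\cG,\cG)-\chi(\cE',\cE').
\]
The right hand side is the pullback of the tangent bundle of the target of $\nu$. Hence $\tilde\nu^*\sqrt{\td M}=e^{-c_1(T_Z)/2}\td(T_Z)$. Now apply Grothendieck--Riemann--Roch.
\end{proof}

\section{Composition with the transposed correspondence}\label{sec-convolution}

Identify $P^\perp_\Q$ with its image $T\subset H^2(S,\Q)$ under $\theta_S$. This doubles the form, so
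\begin{equation}\label{eq-T}
T\cong U^2\oplus\langle-2,-a\rangle .
\end{equation}
Set $V:=H^0(S,\Q)\oplus T\oplus H^4(S,\Q)$ and $\g:=\so(V)$. The Lie algebra $\g$ acts on $H^*(S,\Q)$. It is generated by the cup products with classes in $T$ and their Lefschetz duals, and it contains the grading operator.

Set $Y:=B\times\hat B$ and $\mathsf H:=H_1(Y,\Q)=H_1(B,\Q)\oplus H^1(B,\Q)$. Contraction and cup product identify the Clifford algebra of $\mathsf H$ with $\End H^*(B,\Q)$. Let $\tau\in \mathsf H\otimes H^1(Y,\Q)$ be the tautological element. The variety $Y$ parametrizes the autoequivalences of $D^b(B)$ given by translations and by topologically trivial line bundles. The Chern character of this family is the product of the exponentials of the two components of $\tau$. It therefore equals
\begin{equation}\label{eq-family}
e^{\beta}e^{\tau}\in\End H^*(B,\Q)\otimes H^*(Y,\Q),
\end{equation}
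for some $\beta\in H^2(Y,\Q)$.

\begin{lem}\label{lem-lie}
There is an embedding $\g\to\so(\mathsf H)$, under which cup product with $x\in T$ acts on $H^*(B)$ as cup product with $\theta_B(x)$, and the grading operator acts as the grading operator. The $\g$-module $\mathsf H_\C$ is a sum of half-spin representations.
\end{lem}

\begin{proof}
Apply (\ref{eq-family}) to $A$ instead of $B$. It shows that the pullback of $\theta_y(x)$ to a $J$-orbit is $\frac12(x,\tau^2y)$. So $\theta_B$ is equivariant for the subgroup $\Spin(T_\C)$ of $\Spin(H_1(J,\C))$ fixing $P$. The form $\theta_B(\sigma)$ is holomorphic symplectic. By equivariance, $\theta_B(x)$ is non-degenerate on $H_1(B,\C)$ if $x^2\neq0$, and has half the maximal rank if $x$ is non-zero and isotropic. Applying this to $x\pm ix'$, for orthonormal $x$ and $x'$, we get
\[
(\theta_B(x)^{-1}\theta_B(x'))^2=-1.
\]
These are the Clifford relations. They make $\mathsf H$ a module over the even Clifford algebra of $V$, and the Lemma follows; see \cite[Section 3]{KSV}.
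\end{proof}

The cycle $\tilde\nu_*[\tilde Z]$ induces $z:H^*(S\times B)\to H^*(N)$. Let $z^t$ be induced by the transposed cycle, and set
\[
k:=z^t\circ z\in\End H^*(S,\Q)\otimes\End H^*(B,\Q).
\]
The Lie algebra $\g\oplus\g$ acts on this tensor product. We determine the stabilizer of $k$ in Lemma \ref{lem-stabilizer}, using the following computation.

\begin{lem}\label{lem-integral}
There exist $x\in v^\perp\otimes\C$, and a polynomial $\varpi$ in classes of degree $1$ on $M(u)\times M(w)$, such that
\[
\int_{M(u)\times M(w)}\pi_*(1)\,\pi_*(\theta_v(x))\,\varpi\neq0 .
\]
\end{lem}

\begin{proof}
\emph{Step 1: Chern classes.}
Let $x$ satisfy $(x,v)=0$ and $(x,w)=-1$. Normalize $\cG$ and $\cE$ by formal twists with classes in $H^2(M(u),\C)$ and $H^2(M(w),\C)$, so that $\theta_\cG(x)=\theta_\cE(x)=0$. Twist $K^0$, $K^1$, and $\cO_Z(1)$ accordingly. Then (\ref{eq-triangle}) gives $\theta_v(x)=c_1(\cO_Z(1))$. Pushing forward from $\PP(K^0)$ we get
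\[
\pi_*(1)=c_{2a+1}(K^1-K^0),\qquad \pi_*(\theta_v(x))=c_{2a+2}(K^1-K^0).
\]
Both are polynomials in the K\"unneth components of $\ch\cG$ and $\ch\cE$.

\emph{Step 2: Reduction to Hilbert schemes.}
We use the following invariance, for a primitive Mukai vector $y$ with $y^2\geq6$. Consider the integrals over $M(y)$ of polynomials in the K\"unneth components of the universal Chern character, normalized by $x$ as above. They depend only on $(y,x)$, and not on the complex structure of $A$ or the generic stability condition. They are equivariant for the action of $\Spin(H_1(J,\C))$ on $H^*(A,\C)$.

For moduli spaces of sheaves and the integral spin group this is Markman's monodromy theorem \cite[Sections 6--9]{M2}. It extends to the complex group, since the integral stabilizer of $y$ is Zariski dense in the complex one. A Bridgeland moduli space is identified by a Fourier--Mukai transform with a moduli space of twisted sheaves \cite{MYY}. The latter deforms, with its universal sheaf, to an untwisted one \cite{Y2}. Both operations act on $H^*(A)$ through the spin group, so the invariance holds in general.

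Let $A_0$ be an abelian surface with a line bundle $L$, such that $L^2=4$. Set
\[
u_0:=(1,0,-a-2),\qquad w_0:=(1,L,2-a),\qquad x_0:=(0,0,1).
\]
The pairs $(u_0,w_0)$ and $(u,w)$ have the same Gram matrix, and the spin group maps onto $SO(\Lambda_\C)$. So one of its elements takes the first pair to the second. Let $x$ be the image of $x_0$. The Chern character of the relative extension complex is the Mukai pairing of the two universal classes, and the spin group preserves this pairing. We may therefore compute on
\[
M(u_0)\times M(w_0)=\hat A_0\times A_0^{[a+2]}\times\hat A_0\times A_0^{[a]} .
\]
Include in $\varpi$ the class of a point of $\hat A_0\times\hat A_0$. Over $A_0^{[i]}\times A_0^{[j]}$ set
\[
\mathsf E:=\chi(\cO,L)-\chi(I_1,I_2\otimes L),
\]
where $I_1$, $I_2$ are the universal ideal sheaves. This class has rank $i+j$. Given $\gamma\in H^1(A_0)$, let $\mu(\gamma)$ be its pullback under the difference of the two summation maps. It remains to find $\gamma_1$, $\gamma_2$, such that
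\[
n_{ij}:=\int c_{i+j-1}(\mathsf E)\,c_{i+j}(\mathsf E)\,\mu(\gamma_1)\mu(\gamma_2)
\]
is non-zero for $(i,j)=(a+2,a)$.

\emph{Step 3: A trace.}
Set $\ell:=c_1(L)+t$, where $t$ is a formal variable, and $C(\ell):=\sum_{l\geq0} t^lc_{i+j-l}(\mathsf E)$. Regard $C(\ell)$ as an operator on $\bigoplus_iH^*(A_0^{[i]})$. By the theorem of Carlsson and Okounkov \cite[Theorem 1]{CO}, it is the product of an exponential in the Nakajima creation operators $\alpha_{-n}(\ell)$ and an exponential in the annihilation operators $\alpha_n(\ell)$, with coefficients $\pm1/n$.

Set $\ell':=c_1(L)$ and $\gamma:=\epsilon_1\gamma_1+\epsilon_2\gamma_2$, with odd variables $\epsilon_1$, $\epsilon_2$. Conjugation by $e^{\mu(\gamma)}$ multiplies the argument of the $n$-th Nakajima operator by $e^{\pm n\gamma}$. The series
\[
\sum_{i,j}s_1^is_2^j\int C(\ell)\,C(\ell')\,e^{\mu(\gamma)}
\]
is the supertrace of the composition of one such operator with the transpose of another. Set $q:=s_1s_2$ and commute the exponentials around the trace. The supertrace of the remaining grading operator is $1$, because $A_0$ has Euler number $0$. The commutators give
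\[
\exp\int_{A_0}\sum_{n\geq1}\frac{(-1)^{n-1}(s_1^ne^{n\gamma}+s_2^ne^{-n\gamma})\,\ell\ell'+q^n(\ell^2+\ell'^2)}{n(1-q^n)} .
\]
Set $\partial:=s_1\partial_{s_1}-s_2\partial_{s_2}$ and
\[
\Theta:=\prod_{l\geq0}\frac{(1+s_1q^l)(1+s_2q^l)}{(1-q^{l+1})^2}
=\frac{\sum_{n\in\ZZ}s_1^{n(n+1)/2}s_2^{n(n-1)/2}}{\prod_{l\geq1}(1-q^l)^3}.
\]
The second equality is Jacobi's triple product. Taking the coefficient of $t\epsilon_1\epsilon_2$ we get
\[
\sum n_{ij}s_1^is_2^j=\pm\Bigl(\int_{A_0}c_1(L)\gamma_1\gamma_2\Bigr)\,\Theta^4\,\partial^2\log\Theta .
\]
Choose $\gamma_1$, $\gamma_2$ so that the first factor is non-zero. The second factor is $\Theta^3\partial^2\Theta-\Theta^2(\partial\Theta)^2$, which equals
\[
\prod_{l\geq1}(1-q^l)^{-12}\sum_{n\in\ZZ^4}\frac{(n_1-n_2)^2}{2}\,
s_1^{\sum n_l(n_l+1)/2}\,s_2^{\sum n_l(n_l-1)/2}.
\]
All terms are non-negative. The term $n=(1,0,1,0)$ contributes a positive multiple of $s_1^2q^a=s_1^{a+2}s_2^a$.
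\end{proof}

\begin{lem}\label{lem-stabilizer}
The stabilizer of $k$ in $\g\oplus\g$ is the diagonal.
\end{lem}

\begin{proof}
The cycle $\tilde Z$ has middle dimension, so $k$ preserves the total degree. By (\ref{eq-vanishing}), both $z$ and $z^t$ intertwine cup product with $\theta_S(x)+\theta_B(x)$ and cup product with $-\theta_N(x)$, for $x\in T$. So $k$ commutes with the former, and hence with its Lefschetz dual. The stabilizer thus contains the diagonal, which is a maximal subalgebra, since $\g_\C$ is simple.

It remains to show that $k$ does not preserve the grading of $H^*(S)$. Pull the integral of Lemma \ref{lem-integral} back to $N\times J^2$, and use the K\"unneth decomposition of the diagonal of $J^2$. We obtain classes $s\in H^{\leq2}(S)$ and $b,b'\in H^*(B)$, such that
\[
0\neq\int_Nz(s\otimes b)\,z(1\otimes b')=\pm\int_{S\times B}k(s\otimes b)\,(1\otimes b').
\]
So $k(s\otimes b)$ has a non-zero component in $H^4(S)\otimes H^*(B)$.
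\end{proof}

\section{Quantization}\label{sec-quantization}

We work with DQ-algebroids over $\C[[\hbar]]$ in the analytic topology, and use three results.

\begin{enumerate}
\item[(Q1)] A holomorphic symplectic manifold carries a canonical DQ-algebroid. It is compatible with products, and on a complex torus it is the Moyal algebra. A square root of the canonical bundle of a closed smooth Lagrangian deforms to a coherent module without $\hbar$-torsion. The construction is local and functorial in the square root, so it applies to twisted square roots as well. See \cite{DS}, and also \cite{BGKP}.
\item[(Q2)] On compact manifolds, duals and convolutions of bounded coherent complexes are again such complexes. These operations commute with reduction modulo $\hbar$ \cite[Chapter 3]{KS}.
\item[(Q3)] Suppose that a coherent sheaf on a product of two compact manifolds is the kernel of an equivalence. Then each quantization of one factor determines a $*$-quantization of the other, such that the kernel deforms to the kernel of an equivalence. A locally commutative $*$-quantization is a formal deformation of the complex structure, together with an $\cO^*$-gerbe \cite{ABP}.
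\end{enumerate}

Let $b$ be an element of $\hbar\,T_\C[[\hbar]]$, to be chosen in Section \ref{sec-proof}. Give $S$, $B$, $N$ the symplectic forms $\theta_S(\sigma)$, $\theta_B(\sigma)$, $\theta_N(\sigma)$. Twist their canonical algebroids by the locally constant $\C[[\hbar]]^*$-gerbes $\exp\theta_S(b)$, $\exp\theta_B(b)$, $\exp\theta_N(b)$. Twist the third also by the gerbe of square roots of $D$. Denote the results by $\cA_S$, $\cA_B$, $\cA_N$.

\begin{lem}\label{lem-kernel}
There is a bounded coherent complex $\cK_\hbar$ of bimodules over $\cA_S\boxtimes\cA_B$, whose reduction modulo $\hbar$ acts on $H^*(S\times B)$ as $\pm k$.
\end{lem}

\begin{proof}
Let $j:M^\circ\to M$ be the complement of the preimage of $\nu(Z\setminus Z^\circ)$. The gerbe $\exp\theta(b)$ is trivial on $\tilde Z$, by (\ref{eq-vanishing}). So (Q1) deforms $j^*\cL$ to a module $\cL^\circ_\hbar$ over $\cA_S\boxtimes\cA_B\boxtimes\cA_N$.

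The sheaf $\cL$ is Cohen--Macaulay, and $M\setminus M^\circ$ has codimension at least $3$ in its support. Scheja's extension theorem gives $j_*j^*\cL=\cL$ and $R^1j_*j^*\cL=0$. By induction on $l$, the sheaves $j_*(\cL_\hbar^\circ/\hbar^l)$ form a compatible system of flat deformations of $\cL$. Their limit $\cL_\hbar$ is coherent. Let $\cK_\hbar$ be the convolution over $N$ of $\cL_\hbar$ with its dual. The statement follows from (Q2) and Lemma \ref{lem-mukai-vector}.
\end{proof}

We treat the $K3$ factor next. Let $R$ be the orthogonal complement of $T$ in $H^2(S,\ZZ)$.

\begin{lem}\label{lem-K3}
There exist a projective $K3$ surface $X$ and an equivalence $\Phi:D^b(S)\to D^b(X)$, independent of $b$, with the following properties.
\begin{enumerate}
\item The induced isometry maps $V$ into $H^2(X,\Q)$.
\item The kernel of $\Phi$ deforms to a kernel $\cP_\hbar$ between $\cA_S$ and a commutative untwisted formal deformation $X_\hbar$ of $X$. The period of $X_\hbar$ lies in $\Phi(V)\otimes\C[[\hbar]]$.
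\item For every sufficiently large rational number $n$, some ample class on $X$ is orthogonal to $\Phi(T)$ and to $\Phi(1,0,n)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $y_T$ be the projection to $T$ of a class $y\in\Pic(S)$. The discriminant of $P$ is $8a$, so $16a\,y_T$ is the image of a class in $P^\perp\cap\Lambda_{alg}$. By (\ref{eq-gap}) and the choice of $d$, either $y_T=0$ or $y_T^2<-2$.

The lattice $R$ contains a non-zero nef class, namely the restriction of $\pm\theta_v(w)$ \cite{BM}. Let $\delta$ be a $(-2)$-curve not in $R$. Its projection to $R_\Q$ has positive square and meets this nef class non-negatively, so it lies in the positive cone. Hence nefness and ampleness of a class in the closed positive cone of $R$ need only be tested on the $(-2)$-curves in $R$. In particular, the projection of an ample class to $R_\Q$ is ample, and $R$ is generated by classes of smooth curves.

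The lattice $R$ has signature $(1,15)$, and its discriminant group has at most $6$ generators. So it contains a unimodular hyperbolic plane \cite[Corollary 1.13.5]{N1}. After reflections we get an elliptic fibration on $S$ with fiber class $f\in R$, and smooth curves $C_1$, $C_2$ with classes in $R$, such that $(C_1-C_2)f=1$.

Let $X$ be the fine moduli space of stable sheaves on $S$ with Mukai vector $(0,f,1)$. Its universal sheaf, tensored with $\cO_S(C_2-C_1)$, is the kernel of an equivalence. Let $\Phi$ be the inverse equivalence. It takes the structure sheaf of a smooth fiber to that of a point. The complex
\[
\Phi(\omega_{C_1}^{1/2}\oplus\omega_{C_2}^{1/2}[1])
\]
has rank $\pm1$. Compose $\Phi$ with a line bundle so that this complex has trivial determinant. Part (1) follows, since $V$ is orthogonal to $(0,f,0)$ and to $(0,C_1-C_2,0)$.

By (Q3), $\Phi$ deforms to an equivalence of $\cA_S$ with a quantization $\cA_X$ of $X$. The class $b$ restricts to zero on every smooth curve $C$ with class in $R$. So $\omega_C^{1/2}$ deforms to an $\cA_S$-module, by (Q1). Taking a smooth fiber, we see that the structure sheaf of some point of $X$ deforms to an $\cA_X$-module. Suppose that $\cA_X$ is not locally commutative. The leading term of the commutator is then a non-zero bivector field, which vanishes at that point. This is impossible, as $\wedge^2TX$ is trivial. So $\cA_X$ is a formal deformation $X_\hbar$ with a gerbe. The complex displayed above deforms, and its determinant trivializes the gerbe. The determinants of the deformations of the complexes $\Phi(\omega_C^{1/2})$ are line bundles on $X_\hbar$. Their classes span the orthogonal complement of $\Phi(V)$ in $H^2(X,\Q)$. This proves Part (2).

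The support morphism $X\to\PP^1$ has nef fiber class $f_X=\pm\Phi(0,0,1)$, orthogonal to $\Phi(T)$. The argument of the first two paragraphs thus yields an ample class $\eta$ on $X$ orthogonal to $\Phi(T)$. For rational $l\geq0$ the class $\eta+lf_X$ is ample. Its projection to $\Phi(V)$ is a multiple of $\Phi(1,0,-n)$, where $n$ is an increasing affine function of $l$. This proves Part (3).
\end{proof}

Let $\mathcal Q\subset\PP(V_\C)$ be the quadric of isotropic lines. Each $p\in\mathcal Q$ determines a parabolic subalgebra of $\g_\C$. Let $F(p)\subset\mathsf H_\C$ be the subspace annihilated by its nilradical. It has half the dimension, by Lemma \ref{lem-lie}. If $p=(1,\omega,\omega^2/2)$, then $F(p)$ is the graph of
\[
\pm\theta_B(\omega):H_1(B,\C)\to H^1(B,\C).
\]
The sign depends only on conventions.

\begin{lem}\label{lem-torus}
There is a family of $\cA_B$-bimodules parametrized by a commutative formal deformation $Y_\hbar$ of $Y$, and twisted by a gerbe on $Y_\hbar$, which deforms the family of autoequivalences parametrized by $Y$. The Hodge filtration on the first homology of $Y_\hbar$ is $F(p(\hbar))$, where
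\begin{equation}\label{eq-arc}
p(\hbar)=(\hbar,\hbar\omega,\hbar\omega^2/2),\qquad \omega=\kappa_1\sigma/\hbar+\kappa_2b,
\end{equation}
and $\kappa_1$, $\kappa_2$ are non-zero constants independent of $b$.
\end{lem}

\begin{proof}
Compare \cite{BBP} for the case $b=0$. Write $B=W/\Gamma$, and regard $\sigma$ and $b$ as alternating forms on $\Gamma$, via $\theta_B$. The $\cA_B$-modules are the modules over the Moyal algebra of $W$, endowed with operators $U_\gamma$, $\gamma\in\Gamma$, which cover the translations and satisfy
\[
U_\gamma U_{\gamma'}=e^{b(\gamma,\gamma')/2}\,U_{\gamma+\gamma'}.
\]
A pair $(x,\xi)\in W\oplus\Hom(\Gamma,\C)$ defines an automorphism of this crossed product. It translates functions by $x$ and multiplies $U_\gamma$ by $e^{\xi(\gamma)}$. This automorphism makes sense also when $(x,\xi)$ depends holomorphically on parameters and formally on $\hbar$.

The pairs in $0\oplus2\pi i\Hom(\Gamma,\ZZ)$ act trivially. Conjugation by $U_\gamma$ is the automorphism $(\gamma,b(\gamma,\cdot))$. Conjugations by the exponentials of linear functions on $W$ give the automorphisms $(\hbar x,\epsilon\sigma(x,\cdot))$, $x\in W$, for a fixed sign $\epsilon$. Let $Y_\hbar$ be the quotient of $W\oplus\Hom(\Gamma,\C)$ by the subgroup generated by these three kinds of pairs. It reduces to $Y$ modulo $\hbar$. Local sections of the quotient map define families of bimodules. Two such families differ by an inner automorphism, so they are isomorphic, by an isomorphism determined up to a unit on the base. We get the twisted family.

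A pair $(x,\xi)\in\mathsf H_\C$ maps to $(x^{1,0},b(x,\cdot)+2\pi i\xi)$. The Hodge filtration is the kernel of the induced map to the Lie algebra of $Y_\hbar$. After inverting $\hbar$, it is given by the equation
\[
2\pi i\xi=(\epsilon\sigma/\hbar-b)(x,\cdot).
\]
It thus equals $F(p(\hbar))$, as both are subbundles over $\C[[\hbar]]$.
\end{proof}

\begin{lem}\label{lem-complex}
There is a perfect complex $\cH_\hbar$ over $X_\hbar\times X_\hbar\times Y_\hbar$, with the following property. Let $\kappa$ be the Mukai vector of its reduction modulo $\hbar$. Let the first summand of $\g\oplus\g$ act on $H^*(X\times X)$ through $\Phi(V)$, and the second on $H^*(Y)$ through $\mathsf H$. Then the stabilizer of $\kappa$ is the diagonal.
\end{lem}

\begin{proof}
Convolution over $B\times B$ with the family of Lemma \ref{lem-torus} is a functor $\Psi$, from $\cA_B$-bimodules to twisted complexes over $Y_\hbar$. Modulo $\hbar$ it is Orlov's equivalence. By (\ref{eq-family}), it acts on cohomology by
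\[
\varphi\mapsto e^\beta\operatorname{str}(e^\tau\varphi),\qquad \varphi\in\End H^*(B).
\]
The map $\varphi\mapsto\operatorname{str}(e^\tau\varphi)$ is an $\so(\mathsf H)$-equivariant isomorphism onto $H^*(Y)$, since $\End H^*(B)$ is the Clifford algebra; compare \cite{M3}.

Multiplication by $-1$ is an automorphism of $\cA_B$. Let $\cW$ be the image of its graph under $\Psi$. Non-trivial Clifford monomials have trace zero, so the Chern character of $\cW$ is a non-zero multiple of $e^\beta$. Set
\[
\cH_\hbar:=\cW^\vee\otimes\Psi(\cP_\hbar\circ\cK_\hbar\circ\cP_\hbar^{-1}).
\]
This complex is untwisted, and it is perfect by (Q2). The class $\kappa$ is the image of $k$ under a $\g\oplus\g$-equivariant isomorphism. Now apply Lemma \ref{lem-stabilizer}.
\end{proof}

\section{Proofs of Theorems \ref{thm-family} and \ref{main-thm}}\label{sec-proof}

\begin{proof}[\bf Proof of Theorem \ref{thm-family}]
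Choose $n$ as in Lemma \ref{lem-K3}(3), with $2n/c$ a rational square. By (\ref{eq-T}), we may identify $T'$ with
\[
T\oplus\Q(1,0,n)=(1,0,-n)^\perp\subset V.
\]
Regard $V$ as a subspace of $H^2(X,\Q)$, via $\Phi$. Let $\Omega\subset\mathcal Q$ be the component of the period domain of $T'$ containing $[\sigma]$. For $p\in\Omega$, the Hodge structure $F(p)$ on $\mathsf H$ is given by the Kuga--Satake circle in $\Spin(T'_{\mathbb R})$, and so admits a $\Spin(T')$-invariant polarization. Both half-spin representations of $\g_\C$ restrict to the spin representation of $\so(T'_\C)$.

An ample class on $X$ is orthogonal to $T'$. So $X$ is a fiber of a smooth projective family $X_t$ over a Zariski open subset $\cB$ of the quotient of $\Omega$ by a sufficiently small arithmetic subgroup of $\Spin(T')$. The Hodge structures $F(p)$ define an abelian scheme $Y_t$ over $\cB$. Properties (1) and (2) hold.

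We choose $b$ next. Take a formal arc in $\cB$ through the period of $X$, with tangent direction $(1,0,n)$, which is contained in no proper algebraic subvariety. Such an arc exists, since $\C((\hbar))$ has infinite transcendence degree over $\C$. After rescaling and reparametrizing, its period has the form
\[
p(\hbar)=\kappa_1\sigma+\hbar(1,0,n)+\kappa_2\hbar b,\qquad b\in\hbar\,T_\C[[\hbar]].
\]
Being isotropic, this is the vector (\ref{eq-arc}) associated to $b$. So $Y_\hbar$ is the pullback of the family $Y_t$ to the arc.

We claim that $X_\hbar$ also has period $p(\hbar)$. The periods of $X_\hbar$ and $Y_\hbar$ define a formal arc in $\mathcal Q\times\mathcal Q$ through $([\sigma],[\sigma])$. The Chern character of $\cH_\hbar$ is horizontal and lies in the Hodge filtration \cite{BF,Pr}. So this arc lies in the Hodge locus of $\kappa$. That locus contains the germ of the diagonal, by Lemma \ref{lem-complex}. Its Zariski tangent space consists of the elements of $\g^{-1,1}\oplus\g^{-1,1}$ annihilating $\kappa$. By the same Lemma, this is the tangent space of the diagonal. The two germs are thus equal as complex spaces, and the claim follows.

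By the local Torelli theorem, $X_\hbar$ is the pullback of the family $X_t$ to the arc. Hence $X_\hbar\times X_\hbar\times Y_\hbar$ is the completion of a smooth projective scheme over $\C[[\hbar]]$. The cohomology sheaves of $\cH_\hbar$ are algebraic, by GAGA and Grothendieck's existence theorem. So the parallel transport of $\kappa$ is the class of a cycle on the fiber over $\C((\hbar))$. The arc is Zariski dense in $\cB$. Spreading out the cycle, we conclude that $\kappa$ is algebraic on $X_t\times X_t\times Y_t$, for general $t$.

Let $t$ be very general, so that $T(X_t)=T'$. The orthogonal complement $R'$ of $T'$ in $H^*(X_t,\Q)$ consists of algebraic classes. Regard $\kappa$ as a $\g$-equivariant homomorphism
\[
H^*(X_t)\otimes H^*(X_t)\to H^*(Y_t).
\]
It is not invariant under $\g\oplus0$, so it does not vanish on the sum of the non-trivial irreducible submodules. These are copies of $V$, the module $\wedge^2V$, and the traceless part of $\operatorname{Sym}^2V$. As $R'$ contains $(1,0,-n)\in V$, all of them lie in the submodule generated by $(R'\otimes T')\oplus(T'\otimes R')$. Contracting $\kappa$ with a suitable class in $R'$ thus gives a non-zero algebraic homomorphism $T'\to H^*(Y_t)$.
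\end{proof}

Given an abelian variety $Y'$, let $G(Y')\subset GL(H^1(Y',\Q))$ be the subgroup fixing all algebraic classes on all powers of $Y'$. This group is reductive, and every rational class it fixes on a power of $Y'$ is algebraic. Both facts follow from the standard conjectures for complex abelian varieties \cite[Chapters 5 and 6]{An}. Note also that the image $I$ of an algebraic homomorphism from $T(X)$ to the cohomology of a power of $Y'$ is $G(Y')$-invariant. Indeed, if $I\neq0$, then the class of the diagonal of $X$ yields a non-degenerate algebraic tensor in $I\otimes I$.

\begin{proof}[\bf Proof of Theorem \ref{main-thm}]
Consider first a very general $t\in\cB$. Let $\Delta$ be the $8$-dimensional spin representation of $\Spin(7)$, which is orthogonal. The group $G(Y_t)_\C$ commutes with the endomorphisms of $Y_t$, preserves a polarization, and contains the Hodge group. Hence
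\[
\Spin(7)\subset G(Y_t)_\C\subset O(\Delta).
\]
The subalgebra $\so(7)$ of $\so(8)$ is maximal. By Theorem \ref{thm-family}(3), the Lie algebra of $G(Y_t)$ has a non-trivial representation of dimension $7$, so it is not $\so(8)$. The group $\Spin(7)$ is its own normalizer in $O(\Delta)$. Therefore $G(Y_t)_\C=\Spin(7)$, and the Hodge conjecture holds for all powers of $Y_t$.

The abelian variety $KS(X_t)$ is an isogeny factor of a power of $Y_t$. So (\ref{eq-KS}) is the composition of an algebraic embedding $T(X_t)\to H^j(Y_t)$ with a Hodge homomorphism, which is algebraic as well. The class of (\ref{eq-KS}) for $T'$ is flat over a finite cover of $\cB$. By specialization of cycles, the embedding $T'\to\End C(T')$ is algebraic for every $t\in\cB$.

Assume now that $m=2$, so that $T(X)\subset T'$. The group $O(T')(\Q)$ is dense in $O(T')(\mathbb R)$. We may thus change the embedding so that the period of $X$ maps to a point $t\in\cB$. The resulting Hodge isometry $T(X)\to T(X_t)$ is algebraic \cite{Bu,Hu}. As a left $C(T(X))$-module with its Hodge structure, $C(T')$ is a sum of copies of $C(T(X))$. Hence (\ref{eq-KS}) is algebraic for $X$.

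To treat the other values of $m$ we use Varesco's construction of algebraic similarities \cite{Va}. Let $p$ be $2$ or $3$. The invariant lattice of a symplectic automorphism of order $p$ has signature $(3,11)$ or $(3,7)$, respectively. As $\dim T(X)\leq7$, the space $T(X)$ embeds rationally in this lattice, with codimension at least $3$. So $T(X)$ is Hodge isometric to the transcendental space of a $K3$ surface with such an automorphism \cite{N2}. Let $X'$ be the minimal resolution of the quotient. We get an algebraic isomorphism $T(X)\to T(X')$, which multiplies the form by $p$. A similarity identifies the even Clifford algebras and, up to a scalar, the Kuga--Satake embeddings. We may thus replace $X$ by $X'$. At most two such steps reduce $m$ to $2$ modulo squares.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor-rank}]
Assume that $\rho=15$. By Meyer's theorem, $T(X)\cong U^2\oplus W(-1)$, with $W$ positive definite of dimension $3$. It suffices to show that $W$ represents some $m\in\{1,2,3,6\}$. By the Hasse--Minkowski theorem, $W$ fails to represent $m$ only if there is a prime $p$, such that $W_p$ is anisotropic and $-m\det W$ is a square in $\Q_p$.

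Let $p\geq5$. By assumption, the transcendental lattice has a unimodular summand of rank $6$ over $\ZZ_p$. If $\det W$ has even valuation, then $T(X)\otimes\Q_p$ contains a unimodular lattice, and so $W_p$ is isotropic. If the valuation is odd, then $-m\det W$ is not a square. So $p$ excludes no value of $m$. The four values of $m$ lie in distinct square classes in $\Q_2$, and also in $\Q_3$. These two primes thus exclude at most two values in total.

Assume that $\rho\geq16$. Embed $T(X)$ in a space $T_0$ of signature $(2,4)$. By Meyer's theorem, $T_0\oplus\langle2\rangle\cong U^2\oplus\langle x,-a,-c\rangle$, for some $x,a,c>0$. Adding $\langle-2,-x\rangle$ and cancelling $U$ gives
\[
T_0\oplus\langle-x\rangle\cong U^2\oplus\langle-2,-a,-c\rangle .
\]
So Theorem \ref{main-thm} applies.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor-hodge}]
Set $G:=G(KS(X))$. Conjugation by $G$ preserves the space of left multiplications by $T(X)$. So $G$ acts on $T(X)$ by isometries, and it acts on the algebra $C(T(X))\cong\wedge^*T(X)$ of all left multiplications by the induced automorphisms. Left multiplication by a Hodge class in this algebra is an endomorphism of $KS(X)$. Hence $G$ fixes all Hodge classes in $\wedge^*T(X)$.

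Let $\mathsf K$ be the field of Hodge endomorphisms of $T(X)$. We use Zarhin's description of the Hodge group \cite{Za}. If $\mathsf K$ is totally real, the complexified Hodge group is the product of the special orthogonal groups of the eigenspaces of $\mathsf K$. The group $G$ fixes the top exterior power of each eigenspace, so it maps to this product. If $\mathsf K$ is a CM field, the Hodge group is the centralizer of $\mathsf K$ in $O(T(X))$. In that case $\mathsf K$ is generated by its skew-adjoint elements, which are Hodge classes in $\wedge^2T(X)$. In both cases $G$ acts on $T(X)$ through the Hodge group. So (\ref{eq-KS}) takes each Hodge class in $T(X)^{\otimes k}$ to an algebraic class.

Compose (\ref{eq-KS}) with the Lefschetz isomorphism for $H^2(KS(X)^2)$, and then with the transpose of (\ref{eq-KS}). We get an algebraic element of $\mathsf K$, which is non-zero by the Hodge--Riemann relations. Its inverse is a polynomial in it. So (\ref{eq-KS}) has an algebraic left inverse, and all Hodge classes in $T(X)^{\otimes k}$ are algebraic on $X^k$. The Corollary follows, since $H^*(X,\Q)$ is spanned by $T(X)$ and algebraic classes.
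\end{proof}

\end{document}
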